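# Counting Perron numbers and algebraic integers of bounded house, uniformly in the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calegari and Huang counted all, Perron, totally real and totally complex algebraic integers of fixed degree $N$ and house at most $X$, as $X\to\infty$. We prove asymptotic formulas for all four classes as $N\to\infty$, uniformly in $X\ge X_0$. Here $X_0$ is any number above Kronecker's threshold, which is $2$ in the totally real case and $1$ otherwise. For fixed $X$ the volume must be corrected by an explicit theta series in infinitely many variables. We deduce an asymptotic formula for the number of isogeny classes of abelian varieties of large dimension over a fixed prime field.

## 1. Introduction

Let $\mathcal N(N,X)$ be the number of monic irreducible $f\in\mathbb Z[x]$ of degree $N$ whose roots have modulus at most $X$. Let $\mathcal N^P$ count those that are *Perron*, meaning that exactly one root has maximal modulus. Let $\mathcal N^+$ count those with only real roots, and $\mathcal N^-$ ($N$ even) those with no real root.

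Let $D_N^*$ be the volume of the corresponding set of real monic polynomials with $X=1$. With $I_k=2^{2k+1}k!^2/(2k+1)!$, one has [CH]
$$D_N=\prod_{n=1}^N I_{\lfloor (n-1)/2\rfloor},\quad D_N^P=\frac{D_N}{2\lfloor N/2\rfloor+1},\quad D_N^+=\prod_{k=0}^{N-1}\frac{I_k}{2^k},\quad D_{2n}^-=2^{2n(n-1)}\binom{2n}{n}D_{2n}^+,$$
and $D_N^-/D_N\asymp N^{-3/8}$.

### Previous results

The main theorem of Calegari and Huang [CH, Theorem 1.1] is
$$\mathcal N^*(N,X)=D_N^*X^{N(N+1)/2}\bigl(1+O_N(1/X)\bigr).\tag{1}$$
Counts by signature were also obtained by Akiyama and Pethő [AP]. As Calegari and Huang point out, the dependence of the error on $N$ prevents conclusions about algebraic integers of bounded house and large degree, which is the setting of Thurston's question about Perron numbers.

For Weil $q$-polynomials of degree $2g$, which correspond to the totally real case with $X=2\sqrt q$, DiPippo and Howe [DH] made the error explicit. Their estimate is useful only when $q$ exceeds roughly $6^{2g^2}$. For fixed $q$, their lower bound and the upper bound of Lipnowski and Tsimerman [LT] determine the number of Weil polynomials up to a factor $\exp(O(g\log g))$. Orloski and Talebizadeh Sardari [OT] count algebraic integers with a prescribed distribution of conjugates up to a factor $\exp(O(N^{2-c}))$. To my knowledge, no asymptotic formula for the count itself was known at any fixed $X$ above Kronecker's threshold.

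### New results

Write $e(t)=e^{2\pi it}$. Let $\mathbf n=(n_1,n_2,\dots)$ run over the finitely supported integer sequences. With $\mu$ the Möbius function, put
$$c_k(\mathbf n)=\sum_{r\ge1}\frac{\mu(r)}r\,n_{kr},\qquad \Theta(X)=\sum_{\mathbf n}\exp\Bigl(-2\pi^2\sum_{k\ge1}\frac{X^{2k}}k\,c_k(\mathbf n)^2\Bigr).$$
For the totally real case, let $Z_1,Z_2,\dots$ be independent standard Gaussians, and put
$$\tau_k=\Bigl(\frac X2\Bigr)^k\Bigl[1_{2\mid k}N\binom k{k/2}+\sum_{0\le i<k/2}\binom ki\Bigl(\sqrt{2(k-2i)}\,Z_{k-2i}-1_{2\mid k}\Bigr)\Bigr],$$
$$\Theta_N^+(X)=\sum_{\mathbf n}\mathbb E\,e\Bigl(\sum_k c_k(\mathbf n)\tau_k/k\Bigr).$$
Let $\Theta^*$ mean $\Theta_N^+(X)$ for the totally real class, and $\Theta(X)$ for the other three.

**Theorem 1.** Fix $X_0>1$, or $X_0>2$ for the totally real class. Uniformly for $X\ge X_0$ and all $N$, the series $\Theta^*$ converges absolutely, $\Theta^*\asymp1$, and $\Theta^*=1+O(e^{-X^2})$.

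(a) Fix $\varepsilon>0$ and $A\ge0$. For the unrestricted, Perron and totally real classes, all $N\ge N_0(X_0,\varepsilon,A)$ and all $X\ge X_0$,
$$\mathcal N^*(N,X)=D_N^*X^{N(N+1)/2}\Bigl(\Theta^*+O_{X_0,\varepsilon,A}\bigl(N^{-1/2+\varepsilon}X^{-A}\bigr)\Bigr).$$

(b) For all even $N\ge N_0(X_0)$ and all $X\ge X_0$,
$$\mathcal N^-(N,X)=D_N^-X^{N(N+1)/2}\Bigl(\Theta(X)+O_{X_0}\bigl(N^{-1/100}\bigr)\Bigr).$$

This has the following immediate consequences.

- For every fixed $X>1$, the proportion of Perron polynomials is asymptotic to $1/N$.
- Since $\Theta(X)>1$, the main term of (1) is not the asymptotic value of $\mathcal N$, $\mathcal N^P$ or $\mathcal N^-$ for any fixed $X>1$.
- For the classes in (a), formula (1) holds with a constant independent of $N$; use (1) itself for $N<N_0$. Its error $O(1/X)$ improves to $O(X^{-A})$ in every sufficiently large degree.

**Corollary 2.** Fix a prime $p$. As $g\to\infty$, the number of isogeny classes of $g$-dimensional abelian varieties over $\mathbb F_p$ is
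$$\bigl(\vartheta(p)+O(g^{-1/2+\varepsilon})\bigr)D_g^+(2\sqrt p)^{g(g+1)/2},$$
where
$$\vartheta(p)=\sum_{\mathbf n}\exp\Bigl(-4\pi^2\sum_k\frac{p^kc_k(\mathbf n)^2}k\Bigr)\cos\Bigl(2\pi\sum_{2\mid k}\frac{p^{k/2}c_k(\mathbf n)}k\Bigr)>0.$$

Section 3 shows that the sums over all but the first $N^{1/100}$ coefficients can be replaced by integrals. Sections 4 and 5 treat the first coefficients by Poisson summation. Section 6 supplies an extra argument for the totally complex class.

## 2. Notation and random models

Identify $P=x^N+a_1x^{N-1}+\dots+a_N$ with $(a_k)\in\mathbb R^N$. We treat two cases together.

- **Disc case.** $\Omega_N$ is the set of $P$ with all roots in the closed unit disc, $Y=X$, and $Q_P(z)=z^NP(1/z)$.
- **Interval case**, used for the totally real class. $\Omega_N$ is the set of $P$ with all roots in $[-2,2]$, $Y=X/2$, and $Q_P(z)=z^NP(z+1/z)$.

Thus $Y\ge Y_0>1$. The polynomial $f(x)=Y^NP(x/Y)$ is integral exactly when $a_k\in Y^{-k}\mathbb Z$ for all $k$. Write $\Omega=\Omega_N$, and let $\mathcal E\subset\Omega$ be the set of real polynomials in the class considered. Throughout, $N$ is large. Constants may depend on $Y_0,\varepsilon,A$, but never on $N$ or $Y$.

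Put $V_n=\operatorname{vol}\Omega_n$ and $V=V_N$. In the interval case $V_n=2^{n(n+1)/2}D_n^+$. The formulas of §1 give
$$V_n/V_{n-1}\asymp n^{-1/2},\qquad \operatorname{vol}\mathcal E\gg V/N.\tag{2}$$

Define $u_k(Q)$ by $-\log Q(z)=\sum u_k(Q)z^k$, and write $u_k=u_k(Q_P)$. Then $u_k+a_k$ is a polynomial in $a_1,\dots,a_{k-1}$, and $|u_k|\le2N$ on $\Omega$. Hence, as in [LT],
$$\text{on $\Omega$, given $a_1,\dots,a_{k-1}$, the coefficient $a_k$ lies in an interval of length $4N$.}\tag{3}$$

### Schur parameters

Given $\gamma_n\in[-1,1]$, put $P_0=Q_0=1$ and
$$P_n=zP_{n-1}+\gamma_nQ_{n-1},\qquad Q_n=Q_{n-1}+\gamma_nzP_{n-1}.$$
Then $Q_n(z)=z^nP_n(1/z)$. On $|z|<1$, the function $b_n=P_n/Q_n$ satisfies $|b_n|\le1$ and
$$b_n=\frac{zb_{n-1}+\gamma_n}{1+\gamma_nzb_{n-1}},\qquad Q_n=\prod_{i\le n}(1+\gamma_izb_{i-1}).\tag{4}$$

Take the $\gamma_n$ independent, with densities proportional to $(1+t)^{\kappa_n^+}(1-t)^{\kappa_n^-}$. Call this law *admissible* if, for some $\beta\in\{1,2\}$, all $\kappa_n^\pm>-1$ and $|\kappa_n^\pm-\beta n/4|\le3$. Beta integrals give, uniformly over admissible laws,
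$$\mathbb E\gamma_n\ll1/n,\qquad \|\gamma_n\|_q\ll_q n^{-1/2}.$$
For $n\ge100$ the density is $O(\sqrt n)$, and $\mathbb E(1-\gamma_n^2)^{-1}=1+O(1/n)$.

For $(\beta,a)\in\{(2,0),(2,1),(1,0)\}$, *model $(\beta,a)$* is the admissible law
$$(\kappa_n^+,\kappa_n^-)=\begin{cases}\bigl(\beta(n-1)/4+a,\ \beta(n-1)/4\bigr),&n\text{ odd},\\ \bigl(\beta(n-2)/4+a+1,\ \beta n/4-1\bigr),&n\text{ even}.\end{cases}$$
We use three known facts.

**(M1)** In model $(2,0)$, $P_N$ is uniform on the disc region $\Omega_N$. Indeed, the Schur–Cohn map $(P_{n-1},\gamma_n)\mapsto P_n$ has Jacobian $(1+\gamma_n)^{\lfloor n/2\rfloor}(1-\gamma_n)^{\lfloor(n-1)/2\rfloor}$. This is due to Fam [F]; see [CH, §3].

**(M2)** A uniform real Perron polynomial has $Q_P(z)=(1-tz)Q_{N-1}(tz)$. Here $Q_{N-1}$ follows model $(2,1)$, and $t\in[-1,1]$ is independent with density proportional to $|t|^{N(N+1)/2-1}$. Indeed, splitting off the largest root $t$ has Jacobian $|t|^{N(N+1)/2-1}P_{N-1}(1)$ by [CH], and $P_{N-1}(1)=\prod(1+\gamma_n)$.

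**(M3)** In model $(\beta,a)$, replace $\gamma_{2N}$ by $1$. Then $Q_{2N}=\prod_{i\le N}(1-x_iz+z^2)$, where $(x_i)\in[-2,2]^N$ has density proportional to $\prod_{i<l}|x_i-x_l|^\beta\prod_i(2-x_i)^a$.

Fact (M3) is the theorem of Killip and Nenciu [KN, Theorem 2], with $\gamma_n=-\alpha_{2N-1-n}$ in their notation. Reversing $\gamma_1,\dots,\gamma_{2N-1}$ does not change $Q_{2N}$, as one sees by transposing the product of the recursion matrices. For $(\beta,a)=(1,0)$, it gives $Q_P$ with $P$ uniform on the interval region.

Put $\delta=N^{-5}$ and
$$\omega(P)=\min_{|z|\le1-\delta}|Q_P(z)|\le1.$$

**Lemma 3.** If $P$ is uniform on $\Omega_n$, $n\le N$, and $s\ge1$ is an integer, then $\mathbb E\,\omega(P)^{-s}\le N^{Cs^2}$.

*Proof.* Let $|w|\le1-\delta/2$. Always $|1+\gamma_iw|^{-s}\le(2/\delta)^s$. For $i\ge C_0s$, the inequality $|1+\gamma w|\ge1+\gamma\operatorname{Re}w$ and convexity give
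$$\mathbb E|1+\gamma_iw|^{-s}\le\max_\pm\mathbb E(1\pm\gamma_i)^{-s}=\max_\pm\prod_{l=0}^{s-1}\frac{\kappa_i^++\kappa_i^-+1-l}{2(\kappa_i^\pm-l)}\le e^{Cs^2/i}.$$
Condition successively in (4), using the trivial bound for $i<C_0s$ and for the last factor in (M3). This gives $\mathbb E|Q_P(z)|^{-s}\le N^{Cs^2}$ on $|z|=1-\delta/2$. By Cauchy's formula, $\omega(P)^{-s}$ is at most $2/\delta$ times the mean of $|Q_P|^{-s}$ on that circle. ∎

The next lemma combines two familiar methods: martingale convergence of $Q_n$ (compare [CN]) and loop equations (compare [J]).

**Lemma 4.** In model $(\beta,a)$ there are random variables $U_k$ with
$$\|u_k(Q_n)-U_k\|_q\ll_q2^kn^{-1/2}\qquad(q\ge2).$$
The same bound holds if $\gamma_n$ is replaced by $1$ in $Q_n$. The $kU_k$ are independent Gaussians with variance $2k/\beta$ and mean $(1-2/\beta)1_{2\mid k}-2a/\beta$.

*Proof.* For $|z|=1/2$, (4) gives $|b_n|\le|b_{n-1}|/2+|\gamma_n|$, so $\|b_n\|_q\ll n^{-1/2}$. Hence
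$$\log(1+\gamma_nzb_{n-1})=(\gamma_n-\mathbb E\gamma_n)zb_{n-1}+O_{L^q}(n^{-3/2}).$$
The main terms are martingale differences of norm $O(1/n)$. By Burkholder's inequality, $\log Q_n(z)$ converges in $L^q$ at rate $n^{-1/2}$. Replacing $\gamma_n$ by $1$ changes it by $O_{L^q}(n^{-1/2})$. Cauchy's formula gives the stated bounds.

To identify the limit, use (M3) with $x_i=2\cos\theta_i$. The angles have density
$$\varrho\propto\prod_{i<l}|\cos\theta_i-\cos\theta_l|^\beta\prod_i(1-\cos\theta_i)^a\sin\theta_i$$
on $[0,\pi]^N$. Put $p_k=ku_k=2\sum\cos k\theta_i$ and $\mathcal D=\sum\sin(k\theta_i)\,\partial/\partial\theta_i$. For $F=e(\sum_{l\le d}t_lp_l)$, integration by parts gives
$$\mathbb E\bigl[\mathcal DF+F\cdot(kp_k/2+\mathcal D\log\varrho)\bigr]=0.$$

Write $\equiv$ for equality modulo polynomials in $p_1,p_2,\dots$ that do not depend on $N$. Such polynomials are bounded in $L^1$ by the first part. We have $\mathcal Dp_l\equiv-Nk1_{l=k}$. The cosine polynomials $\sin k\theta\cot\theta$ and $\sin k\theta\cot(\theta/2)$ have constant terms $1_{2\mid k}$ and $1$. Next, put
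$$J(\theta,\phi)=(\sin k\theta-\sin k\phi)\cot\frac{\theta-\phi}2=\cos k\theta+\cos k\phi+2\sum_{0<l<k}\cos\bigl(l\theta+(k-l)\phi\bigr).$$
The sum of $J$ over all ordered pairs of the $2N$ angles $\pm\theta_i$ is $\equiv4Np_k$. Pairs with the same index contribute $\equiv4N1_{2\mid k}$. The others contribute $8\mathcal D\sum_{i<l}\log|\cos\theta_i-\cos\theta_l|$. Therefore
$$\mathcal D\log\varrho\equiv N\bigl(\tfrac\beta2p_k+(1-\tfrac\beta2)1_{2\mid k}+a\bigr).$$
Divide by $N$ and let $N\to\infty$. The limit law satisfies
$$k\,\mathbb E\,\partial F/\partial p_k=\mathbb E\bigl[F\cdot\bigl(\tfrac\beta2p_k+(1-\tfrac\beta2)1_{2\mid k}+a\bigr)\bigr].$$
These differential equations for the characteristic function have the stated Gaussian as their unique solution. ∎

For $P$ uniform in the unrestricted, Perron or totally real region, we obtain a coupling with
$$\mathbb E|u_k-u_k^\infty|\ll2^kN^{-1/2},\qquad u_k^\infty=\begin{cases}Z_k/\sqrt k&\text{(disc case)},\\ \sqrt{2/k}\,Z_k-1_{2\mid k}/k&\text{(interval case)}.\end{cases}\tag{5}$$
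In the Perron case $u_k=t^k(1/k+u_k(Q_{N-1}))$, and we take $u_k^\infty=(\operatorname{sgn}t)^k(1/k+U_k)$. The term $1/k$ cancels the mean of $U_k$, and $\mathbb E(1-|t|^k)\ll k/N^2$.

## 3. Replacing the later sums by integrals

A *$Y$-grid* prescribes, for every $k$ and every $(a_1,\dots,a_{k-1})$, a coset of $Y^{-k}\mathbb Z$ in which $a_k$ must lie. For $x\in\mathbb R^j$, let $B_x$ be the slice of a set $B$ on which $(a_1,\dots,a_j)=x$. Given a grid, put
$$\nu_j(B)=Y^{-j(j+1)/2}\sum_x\operatorname{vol}_{N-j}(B_x),$$
where $x$ runs over the points allowed by the grid. For the *standard grid* $a_k\in Y^{-k}\mathbb Z$, the quantity $Y^{N(N+1)/2}\nu_N(\mathcal E)$ counts the integer polynomials in our class, including reducible ones.

Put $K=\lfloor N^{1/100}\rfloor$.

**Proposition 5.** For all four classes, $|\nu_N(\mathcal E)-\nu_K(\mathcal E)|\le Y^{-K/3}V$.

We first show that polynomials with very small $\omega$ are rare for the measures $\nu_j$.

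**Lemma 6.** For $1\le j\le N/4$, $x\in\mathbb R^j$ and integers $s\ge1$,
$$\int_{\Omega_x}\omega(P)^{-s}\,dP\le N^{C(j+s^2)}V.$$

*Proof.* By (3) it suffices to treat even $j\le N/3$. Factor $P\in\Omega$ into $n=\lfloor N/2\rfloor$ real monic quadratics $R_i$ and at most one linear factor. We claim that
$$\sum_{i<l}\log|\operatorname{Res}(R_i,R_l)|\le CN\log N.\tag{6}$$
Write $Q_{R_i}=\prod(1-\zeta z)$, with two factors in the disc case and four in the interval case. Then $|\operatorname{Res}(R_i,R_l)|$, respectively its square, is the product of the corresponding distances $|\zeta-\zeta'|$. With $\rho=1-1/N$,
$$|\zeta-\zeta'|\le|1-\zeta\bar\zeta'|\le\rho^{-1}|1-\rho\zeta\bar\zeta'|,$$
$$\sum_{\zeta,\zeta'}\log|1-\rho\zeta\bar\zeta'|=-\sum_{k\ge1}\frac{\rho^k}k\Bigl|\sum\zeta^k\Bigr|^2\le0.$$
The $O(N)$ pairs coming from a single $R_i$ each contribute at least $-\log N$ to the double sum. This proves (6).

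Let $F$ be the product of $j/2$ of the $R_i$, chosen uniformly at random, and let $G=P/F$. A given pair of quadratics is separated with probability $O(j/N)$, the same for all pairs. The linear factor contributes at most $O(j)$. So (6) gives
$$\mathbb E\log|\operatorname{Res}(F,G)|\le Cj\log N.$$
Evaluating $Q_G$ at a point where $\omega(P)$ is attained gives
$$\mathbb E\log\omega(G)\le\bigl(1-\tfrac j{2n}\bigr)\log\omega(P)+\log4\le\tfrac12\log\omega(P)+\log4.$$
Hence every $P\in\Omega$ has a factorization $FG$ with $G\in\Omega_{N-j}$ and
$$|\operatorname{Res}(F,G)|\,\omega(P)^{-s}\le N^{C(j+s)}\omega(G)^{-2s}.\tag{7}$$

Multiplication $(F,G)\mapsto FG$ has Jacobian $\pm\operatorname{Res}(F,G)$. For fixed $G$, the first $j$ coefficients of $FG$ are a unipotent affine function of those of $F$. So $x$ and $G$ determine $F$, and the resulting map $G\mapsto FG$ into the slice has Jacobian $\pm\operatorname{Res}(F,G)$. The $G$ for which $FG\in\Omega$ and (7) holds map onto $\Omega_x$. By change of variables,
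$$\int_{\Omega_x}\omega^{-s}\le N^{C(j+s)}\int_{\Omega_{N-j}}\omega^{-2s}.$$
Now apply Lemma 3 and (2). ∎

**Lemma 7.** For $(\log N)^5\le j\le N$, $i\in\{j-1,j\}$ and any $Y$-grid,
$$\nu_i\{P\in\Omega:\omega(P)<Y^{-j/2}\}\le Y^{-j}V.$$

*Proof.* Suppose $j\le N/4$, and take $s=\lceil(\log N)^2\rceil$. By (3) and Lemma 6, the measure is at most $(5N)^jY^{-sj/2}N^{C(j+s^2)}V\le Y^{-j}V$.

Suppose $j>N/4$. Then $|Q_P(w)|<Y^{-N/8}$ for some $|w|=1-\delta$. Harnack's inequality for $2N\log2-\log|Q_P|\ge0$ gives $|Q_P(z)|\le16Y^{-N/9}$ on $|z-w|\le\delta/N$. This disc contains one of $N^{O(1)}$ fixed discs of radius $\delta/(2N)$ centred on $|z|=1-\delta$.

Fix one of these discs. Its image under $1/z$, respectively $z+1/z$, contains $N$ points at mutual distances at least $N^{-C}$. Every $P$ assigned to the disc is $O(Y^{-N/9})$ at these points.

Let $P,P'$ be two such polynomials with the same $a_1,\dots,a_{k-1}$, where $k>N-\sqrt N$. Then $\deg(P-P')\le N-k$. Lagrange interpolation at $N-k+1$ of the points gives
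$$|a_k-a_k'|\le N^{C\sqrt N}Y^{-N/9}\le Y^{-N/10}.$$
So each such coordinate, whether summed or integrated, contributes a factor at most $2Y^{-N/10}$. By (3), every other coordinate contributes at most $5N$. The total is at most $N^C(5N)^N(2Y^{-N/10})^{\sqrt N}$. This is at most $Y^{-N}V$, since $V\ge N^{-CN}$. ∎

Let $T_j=x^{N-j}$ in the disc case. In the interval case let $T_j(z+1/z)=z^{N-j}+z^{j-N}$ for $j<N$, and $T_N=1$. Thus $T_j$ is monic of degree $N-j$. Put $r=1+N^{-2}$.

**Lemma 8.** There is an affine map $\Sigma$ of the form
$$a_k\mapsto r^{-k}a_k+(\text{a function of }a_1,\dots,a_{k-1})$$
such that $\Sigma(P+tT_j)\in\Omega$ whenever $P\in\Omega$, $1\le j\le N$ and $|t|\le c\,\omega(P)$. Here $c>0$ is absolute.

*Proof.* In the disc case, $|P(x)|\ge\omega(P)|x|^N$ on $|x|=(1-\delta)^{-1}<r$. By Rouché's theorem, $(\Sigma P)(x)=r^{-N}P(rx)$ works.

In the interval case we use de Bruijn's operator [dB]
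$$SP(x)=\tfrac12\bigl(P(x+i\eta)+P(x-i\eta)\bigr),\qquad\eta=N^{-4}.$$
For real $x$, write $x+i\eta=z+1/z$ with $|z|<1$. Since $\eta\le|z|^{-1}-|z|$, we have $|z|\le1-\delta$. Hence $|P(x+i\eta)|\ge\omega(P)$.

The argument of $P(x+i\eta)$ decreases continuously from $N\pi$ to $0$. At $x=-2r$ and $x=2r$ it is within $1/N$ of these limits. So $SP$ takes values of alternating sign and modulus at least $\omega(P)/2$ at $N+1$ points of $[-2r,2r]$.

On that interval $|z|^{-1}\le1+O(1/N)$, so $ST_j=O(1)$. Thus $S(P+tT_j)$ has $N$ roots in $[-2r,2r]$. Take $(\Sigma P)(x)=r^{-N}(SP)(rx)$. ∎

*Proof of Proposition 5.* We compare sums with integrals one line at a time, as in Davenport's lemma. On any line, membership of $\mathcal E$ is a first-order condition with at most three quantified real variables and $O(1)$ polynomials of degree $O(N)$. A cylindrical algebraic decomposition of $\mathbb R^4$ adapted to such polynomials has $N^{O(1)}$ cells [BPR]. So $\mathcal E$ meets each line in at most $N^C$ intervals or points.

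Put $j_0=\lceil(\log N)^5\rceil$ and let $j>j_0$. Foliate the support of $\nu_{j-1}$ by the lines $P+\mathbb RT_j$, parametrized by $a_j$. There is a measure $\sigma$ on these lines such that $\nu_{j-1}$ integrates length, and $\nu_j$ integrates $Y^{-j}$ times the number of points whose $a_j$ is allowed by the grid.

Let $\mathcal L$ be the set of lines containing some $P\in\Omega$ with $\omega(P)\ge Y^{-j/2}$. Applying Lemma 7 to the other lines,
$$|\nu_j(\mathcal E)-\nu_{j-1}(\mathcal E)|\le N^CY^{-j}\sigma(\mathcal L)+2Y^{-j}V.$$

Let $\bar\nu_i$ be the supremum of $\nu_i(\Omega)$ over all $Y\ge Y_0$ and all $Y$-grids. The map $\Sigma$ carries a $Y$-grid to an $rY$-grid, and scales the associated measures by $r^{-N(N+1)/2}\ge1/3$. By Lemma 8,
$$2cY^{-j/2}\sigma(\mathcal L)\le\nu_{j-1}(\Sigma^{-1}\Omega)\le3\bar\nu_{j-1}.$$
Therefore
$$|\nu_j(\mathcal E)-\nu_{j-1}(\mathcal E)|\le N^CY^{-j/2}\bar\nu_{j-1}+2Y^{-j}V.\tag{8}$$

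Taking $\mathcal E=\Omega$ gives $\bar\nu_j\le(1+N^CY_0^{-j/2})\bar\nu_{j-1}+2Y_0^{-j}V$. By (3) and Lemma 6, $\bar\nu_{j_0}\le N^{Cj_0}V$. Hence $\bar\nu_j\le\exp(C(\log N)^6)V$ for all $j\ge j_0$. Insert this in (8) and sum over $j>K$. ∎

## 4. Fourier decay

For nonzero $\xi\in\mathbb R^d$ put
$$H(\xi)=\max_{k\le d}|\xi_k|^{1/(d-k+1)}.$$

**Lemma 9.** Let $R\ge1$ be an integer and $n\ge101dR$. Let $(\gamma_i)_{i\le101dR}$ have an admissible law, and fix the later $\gamma_i\in[-1,1]$ arbitrarily. Then
$$\Bigl|\mathbb E\,e\Bigl(\sum_{k\le d}\xi_ku_k(Q_n)\Bigr)\Bigr|\le\bigl(Cd^2R\,H(\xi)^{-1/8}\bigr)^R.$$

*Proof.* We start with a weak form of the operator van der Corput lemma of Phong and Stein. Suppose $\phi(s,t)$ is a real polynomial of degree at most $2d$, with $|\phi_{st}|\ge\Lambda$ on $[-1,1]^2$. Then
$$\Bigl|\iint e(\phi(s,t))f(s)g(t)\,ds\,dt\Bigr|\ll(d/\Lambda)^{1/4}\|f\|_2\|g\|_2.\tag{9}$$
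Indeed, the $t$-derivative of $\phi(s,t)-\phi(s',t)$ has modulus at least $\Lambda|s-s'|$ and has $O(d)$ intervals of monotonicity. If $T$ is the operator with kernel $e(\phi)$, the kernel of $TT^*$ is therefore
$$\ll\min\Bigl(1,\frac d{\Lambda|s-s'|}\Bigr)\le\Bigl(\frac d{\Lambda|s-s'|}\Bigr)^{1/2}.$$
Schur's test gives (9).

By (4), $-u_l(Q_n)=\sum_{m\le n}L_{m,l}$, where $L_{m,l}=[z^l]\log(1+\gamma_mzb_{m-1})$. Also
$$b_m=\gamma_m+(1-\gamma_m^2)\sum_{i\ge1}(-\gamma_m)^{i-1}(zb_{m-1})^i.$$
By induction, $[z^l](zb_m)$ is a polynomial of degree at most $2l-1$ in the $\gamma_i$ with $m-l<i\le m$. So $L_{m,l}$ has degree at most $2l$ and involves only the $\gamma_i$ with $m-l\le i\le m$. The same induction shows that, for $m>l$,
$$L_{m,l}=\gamma_m\gamma_{m-l}\prod_{m-l<i<m}(1-\gamma_i^2)+(\text{terms free of }\gamma_{m-l}).\tag{10}$$
The logarithm has imaginary part at most $\pi/2$ in modulus on the unit disc, so $|L_{m,l}|\le\pi$ on the cube. By the Markov brothers' inequality, its second partial derivatives are $O(l^4)$.

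Write $H=H(\xi)$. We may assume $H\ge C_1d^{12}$ with $C_1$ large, since otherwise the claim is trivial. Choose $k$ attaining the maximum in $H$. Then $|\xi_k|\ge H$, and $|\xi_l|\le|\xi_k|/H$ for $l>k$.

Consider the $R$ blocks of indices $\{m,\dots,m+k\}$ with $m=100d,200d,\dots,100dR$. No $L_{m',l}$ with $l\le d$ involves two blocks. After conditioning on the variables outside the blocks, the expectation therefore factors over the blocks.

In one block put $\rho=\prod_{m<i<m+k}(1-\gamma_i^2)$. Since $\mathbb E\rho^{-1}\ll1$, we have $\Pr(\rho<H^{-1/2})\ll H^{-1/2}$. By (10), the mixed derivative of the phase in $\gamma_m,\gamma_{m+k}$ is
$$-\xi_k\bigl(\rho+O(d^6/H)\bigr).$$
When $\rho\ge H^{-1/2}$, this has modulus at least $H^{1/2}/2$. The densities of $\gamma_m$ and $\gamma_{m+k}$ have $L^2$ norms $O((dR)^{1/4})$. By (9), the block contributes a factor
$$O\bigl(H^{-1/2}+(dR)^{1/2}d^{1/4}H^{-1/8}\bigr).\qquad∎$$

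## 5. Poisson summation and the proof of Theorem 1(a)

From now on we use the standard grid. Let $t_k$ be the $k$th power sum of the roots of $f=Y^NP(x/Y)$. Define $\mathbf m=(m_1,\dots,m_K)\in\mathbb R^K$ by
$$z^Nf(1/z)\equiv\prod_{d\le K}(1-z^d)^{m_d}\pmod{z^{K+1}},\qquad\text{so that}\qquad m_d=\frac1d\sum_{k\mid d}\mu(d/k)t_k.$$
The map from the first $K$ coefficients of $f$ to $\mathbf m$ is triangular with diagonal entries $-1$. It maps $\mathbb Z^K$ bijectively to itself.

In the disc case $t_k=Y^kku_k$. In the interval case, expanding $(z+1/z)^k$ gives
$$t_k=Y^k\Bigl[1_{2\mid k}N\binom k{k/2}+\sum_{0\le i<k/2}\binom ki(k-2i)u_{k-2i}\Bigr].$$
In both cases
$$m_d=Y^du_d+(\text{an affine function of }u_1,\dots,u_{d-1}).\tag{11}$$
Define $m_d^\infty$, for all $d$, by substituting the $u_k^\infty$ of (5) in these formulas. The definitions in §1 then say that
$$\Theta^*=\sum_{\mathbf n}\mathbb E\,e(\mathbf n\cdot\mathbf m^\infty).$$

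### Continuity of the density

For $P$ uniform on $\mathcal E$, the density $\psi$ of $\mathbf m$ is given by slice volumes, and
$$\nu_K(\mathcal E)=\operatorname{vol}(\mathcal E)\sum_{\mathbf m\in\mathbb Z^K}\psi(\mathbf m).\tag{12}$$
It has compact support. We check that it is continuous for all four classes.

A boundary point of $\mathcal E$ has a multiple root, or has distinct roots satisfying one of
$$z=\pm1,\qquad z=\pm2,\qquad zz'=1,\qquad z=-z',\qquad z^2=z'z''.$$
Prescribing $l\le3$ distinct roots imposes $l$ independent linear conditions on the last three coefficients, while the relation leaves $l-1$ parameters. A double root imposes two conditions and has one parameter. So the boundary lies in a proper algebraic subset of each slice. Dominated convergence now gives continuity.

Consequently $\sum\psi(\mathbf m)=\sum_{\mathbf n\in\mathbb Z^K}\mathbb E\,e(\mathbf n\cdot\mathbf m)$ whenever the right side converges absolutely.

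### Counting frequencies

Let $\mathbf n\ne0$ have its last nonzero entry at $d$. By (11), $\mathbf n\cdot\mathbf m=\text{const}+\sum_{k\le d}\xi_ku_k$, where $\xi_k-Y^kn_k$ is linear in $n_{k+1},\dots,n_d$. Write $H(\mathbf n)=H(\xi)$. Then
$$H(\mathbf n)\ge|\xi_d|\ge Y^d,\qquad\#\{\mathbf n\text{ with given }d:H(\mathbf n)\le H\}\le(2H^d+1)^d\le(3H)^{d^2}.\tag{13}$$
In particular $d\ll\log H(\mathbf n)$.

### The theta series

We have $|\mathbb E\,e(\mathbf n\cdot\mathbf m^\infty)|\le\exp(-H(\mathbf n)^2/d)$. By (13), $\Theta^*$ converges absolutely, and its terms with $H(\mathbf n)\ge H$ sum to $O(e^{-H})$.

By Poisson summation, its partial sum over $\mathbb Z^l$ is the sum over $\mathbb Z^l$ of the density of $(m_1^\infty,\dots,m_l^\infty)$. Given the earlier coordinates, $m_k^\infty$ is Gaussian with variance at least $Y^{2k}/k\gg1$. The sum of such a density over $\mathbb Z$ is $\asymp1$ and equals $1+O(\exp(-2\pi^2Y^{2k}/k))$, whatever its mean. Summing from the last coordinate to the first proves $\Theta^*\asymp1$ and $\Theta^*=1+O(e^{-X^2})$.

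### Large frequencies

Consider the three classes in (a). Put $R(H)=\min(K^3,\lfloor H^{1/100}\rfloor)$. For $\mathbf n\in\mathbb Z^K$ with $H=H(\mathbf n)$ above a constant $H_0$, we claim
$$|\mathbb E\,e(\mathbf n\cdot\mathbf m)|\le2H^{-R(H)/20}.\tag{14}$$
For (M1) and (M3), this follows from Lemma 9 and $d\ll\log H$.

For (M2), condition on $t$, which replaces $\xi_k$ by $t^k\xi_k$. If $|t|^d\ge H^{-1/2}$, the new value of $H$ is at least $H^{1/2}$. Lemma 9 with $R=R(H)$ then gives $(Cd^2RH^{-1/16})^R\le H^{-R/20}$. The other values of $t$ have probability $H^{-N(N+1)/(4d)}\le H^{-R}$. This proves (14).

Since $d\le\min(K,C\log H)$, the ratio $R(H)/d^2$ is as large as we wish once $H_0$ and $N$ are large. Dyadic summation using (13) gives, for $H\ge H_0$,
$$\sum_{\mathbf n\in\mathbb Z^K,\ H(\mathbf n)\ge H}|\mathbb E\,e(\mathbf n\cdot\mathbf m)|\le H^{-R(H)/40}.\tag{15}$$
Take $H_1=\max(Y,(\log N)^{200})$, so that $R(H_1)\ge\lfloor(\log N)^2\rfloor$. At $H=H_1$, both (15) and the tail of $\Theta^*$ are $O(N^{-1}Y^{-A})$.

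### Small frequencies

Nonzero $\mathbf n$ with $H(\mathbf n)<H_1$ exist only if $Y<(\log N)^{200}$. By (13), there are $N^{o(1)}$ of them. Each has $d\ll\log\log N$ and $\max|\xi_k|\le N^{o(1)}$. By (5), replacing $\mathbf m$ by $\mathbf m^\infty$ in all these terms costs $N^{-1/2+o(1)}$, which is $O(N^{-1/2+\varepsilon}Y^{-A})$ in this range of $Y$.

Together with (12), Proposition 5 and (2), this gives
$$\nu_N(\mathcal E)=\operatorname{vol}(\mathcal E)\bigl(\Theta^*+O(N^{-1/2+\varepsilon}Y^{-A})\bigr).\tag{16}$$

### Reducible polynomials

The number of standard grid points in $\Omega_n$ is $O(V_nY^{n(n+1)/2})$ for every $n$. This follows from (16) for large $n$, and from (3) for bounded $n$. By (2), the number of reducible $f$, divided by $VY^{N(N+1)/2}$, is therefore
$$\ll\sum_{1\le i\le N/2}\frac{V_iV_{N-i}}{V}Y^{-i(N-i)}\ll\sum_{i\ge1}\bigl(C\sqrt N\,Y^{-N/2}\bigr)^i\ll\sqrt N\,Y^{-N/2}.\tag{17}$$
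This is negligible for every class. Since $\operatorname{vol}(\mathcal E)Y^{N(N+1)/2}=D_N^*X^{N(N+1)/2}$, part (a) follows. ∎

## 6. Proof of Theorem 1(b)

Let $N$ be even, and work in model $(2,0)$. Up to a null set, $\mathcal E$ is the event that $b_N>0$ on $(-1,1)$. Recall that $\Pr(\mathcal E)\asymp N^{-3/8}$. We show that this event hardly depends on the early Schur parameters, which govern the Fourier expansion.

Put $M=102K^4\asymp N^{0.04}$, and let $\mathcal F$ be the $\sigma$-field generated by $(\gamma_n)_{n>M}$. Let $W\ge0$ be the Fejér kernel of $\mathbb R^K/\mathbb Z^K$ evaluated at $\mathbf m$. By continuity of $\psi$, we have $\mathbb E[W1_{\mathcal E}]\to\nu_K(\mathcal E)/V$ as its order tends to infinity. The estimates below hold uniformly for all sufficiently large orders.

Lemma 9 shows that (15) holds conditionally on $\mathcal F$, for any admissible law. By (13) there are $O(1)$ frequencies with $H(\mathbf n)<H_0$. Hence
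$$\mathbb E[W\mid\mathcal F]\ll1\quad\text{for every admissible law of }\gamma_1,\dots,\gamma_M.\tag{18}$$

For the small frequencies of §5, replace $u_k(Q_N)$ by $u_k(Q_M)$, which is independent of $\mathcal F$. Then compare the resulting expectation with that for $U_k$. Lemma 4 gives
$$\|\mathbb E[W\mid\mathcal F]-\Theta(X)\|_{1000}\le N^{o(1)}M^{-1/2}.$$
By Hölder's inequality, every $\mathcal T\in\mathcal F$ with $\Pr(\mathcal T)\ge1/N$ satisfies
$$\mathbb E[W1_{\mathcal T}]=\Pr(\mathcal T)\bigl(\Theta(X)+O(N^{-1/100})\bigr).\tag{19}$$

For $n\ge M$, let $\tilde b_n$ solve (4) with $\tilde b_M=1$. Let $\mathcal T\in\mathcal F$ be the event that $\tilde b_N>0$ on $(-1,1)$.

**Lemma 10.** Up to a null set $\mathcal E\subset\mathcal T$, and $\mathbb E[(1+W)1_{\mathcal T\setminus\mathcal E}]\ll N^{-0.44}$.

Since $0.44-3/8>1/100$, part (b) follows from this lemma, (19), Proposition 5 and (17).

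*Proof.* The substitution $\gamma_n\mapsto(-1)^n\gamma_n$ preserves our law and the class of admissible laws. It replaces $b_N(x),\tilde b_N(x)$ by $b_N(-x),\tilde b_N(-x)$. So it suffices to consider $x\in[0,1)$, with an arbitrary weight $W'\ge0$ satisfying (18).

Let $g_n,h_n,\tilde h_n$ be the inverse hyperbolic tangents of $\gamma_n,b_n(x),\tilde b_n(x)$. Then
$$h_n=F_x(h_{n-1})+g_n,\qquad F_x(h)=\operatorname{artanh}(x\tanh h),\qquad0\le F_x'\le x.$$
Thus $\Delta_n=\tilde h_n-h_n$ satisfies $0\le\Delta_{M+1}\le2\operatorname{artanh}x$ and $0\le\Delta_{n+1}\le x\Delta_n$ for $n>M$. This proves the inclusion. It remains to bound the weight of the event that $\mathcal T$ holds and $h_N(x)\le0$ for some $x$. Put $\lambda=N^{-0.99}$.

*Step 1: the range $x\le1-\lambda$.* Here $\Delta_N\le N^{-10}$, so the event forces $\min_{[0,1-\lambda]}\tilde h_N\in[0,N^{-10}]$. This minimum is $\mathcal F$-measurable, and equals $g_N$ plus a function of the earlier variables. The density of $g_N$ is $O(\sqrt N)$. By (18), the weight is $O(N^{-9})$.

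*Step 2: a bound on $\Delta_N$ for $x\ge1-\lambda$.* Put $u=(1-x)/(1+x)\le\lambda$ and $y_n=e^{-2h_n}$. Then
$$y_0=0,\qquad y_n=e^{-2g_n}\frac{y_{n-1}+u}{1+uy_{n-1}}.$$
Define
$$w_n=e^{2(g_{M+1}+\dots+g_n)},\qquad S_1=\sum_{i=1}^Me^{-2(g_i+\dots+g_M)},\qquad S_2=\sum_{M\le n<N/2}w_n^{-1}.$$
We have $y_M\le uS_1$. Both $v_n=w_ny_n$ and $\tilde v_n=w_ne^{-2\tilde h_n}$ satisfy
$$v_{n+1}=\frac{v_n+uw_n}{1+uv_n/w_n},$$
with $v_M=y_M$ and $\tilde v_M=0$. This map is $1$-Lipschitz on $[0,\infty)$, so $v_n-\tilde v_n\le uS_1$. Put $v^*=\max_{M\le n\le N/2}\tilde v_n$. Since $2\Delta_n=\log(v_n/\tilde v_n)$ is nonincreasing, $2\Delta_N\le uS_1/v^*$.

The recursion and Cauchy–Schwarz give
$$v^*\ge ue^{-uv^*S_2}\sum_{M\le n<N/2}w_n\gg ue^{-uv^*S_2}N^2/S_2.$$
So either $v^*\ge1/(uS_2)$ or $v^*\gg uN^2/S_2$. In both cases $\Delta_N\le C\lambda^2S_1S_2$. With $\Xi=\inf_{[1-\lambda,1)}\tilde h_N$, our event therefore forces
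$$0\le\Xi\le C\lambda^2S_1S_2.\tag{20}$$

*Step 3: anticoncentration.* We claim that, for $0<\rho\le1$,
$$\Pr(0\le\Xi\le\rho\mid\gamma_1,\dots,\gamma_{N/2})\ll N^{0.005}\rho+N^{-10}.\tag{21}$$
Let $J=\lfloor c/\lambda\rfloor$ with $c$ a small constant. Condition on everything except $\mathbf g=(g_n)_{N-J<n\le N}$. Let $\mathcal G$ be the convex set on which $|g_n+\dots+g_N|\le1$ for all $N-J<n\le N$. These sums have $L^q$ norm $O_q(\sqrt{J/N})$ for every $q$, so $\Pr(\mathcal G^c)\ll N^{-10}$.

Suppose $\mathbf g\in\mathcal G$, $x\ge1-\lambda$ and $|\tilde h_N(x)|\le2$. As long as $|\tilde h_n|\le4$, we have $\tilde h_{n-1}=\tilde h_n-g_n+O(\lambda)$. For small $c$, backward induction gives $|\tilde h_n|\le4$ for all $n\ge N-J$. Hence $F_x'(\tilde h_n)\ge1-O(\lambda)$ for these $n$. By the chain rule, the derivative of $\tilde h_N(x)$ in the direction $\mathbf 1=(1,\dots,1)$ is at least $J/2$.

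Each $\tilde h_N(x)$ is increasing in this direction. Suppose $t<t'$ and both $\mathbf g+t\mathbf 1$ and $\mathbf g+t'\mathbf 1$ lie in $\mathcal G\cap\{0\le\Xi\le\rho\}$. Choosing $x$ that nearly attains the infimum at $t'$, we get $t'-t\le2\rho/J$.

If $\phi$ is the density of $\mathbf g$, integration along these lines bounds the probability of this set by $(2\rho/J)\|\partial_{\mathbf 1}\phi\|_1$. Finally,
$$\partial_{\mathbf 1}\log\phi=\sum_n\bigl(\kappa_n^+-\kappa_n^--(\kappa_n^++\kappa_n^-+2)\gamma_n\bigr)$$
is a sum of $J$ independent centred terms of variance $O(N)$. So $\|\partial_{\mathbf 1}\phi\|_1\ll\sqrt{JN}$, and (21) follows.

*Step 4: the weight of (20).* The beta integral gives
$$\mathbb Ee^{-g_n}=\frac{\Gamma(\kappa_n^++\frac12)\Gamma(\kappa_n^-+\frac32)}{\Gamma(\kappa_n^++1)\Gamma(\kappa_n^-+1)}=\exp\Bigl(\frac{(-1)^{n+1}}{2n}+O(n^{-2})\Bigr).$$
Products of these means over intervals of indices are therefore $\asymp1$. Weighting the law by $e^{-(g_i+\dots+g_M)}$ shifts exponents by $\mp\frac12$ and leaves it admissible. Since $S_1^{1/2}\le\sum_ie^{-(g_i+\dots+g_M)}$, (18) gives $\mathbb E[W'S_1^{1/2}\mid\mathcal F]\ll M$.

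By Markov's inequality, the weight of (20) is
$$\ll\mathbb E\bigl[1_{\Xi\ge0}\min\bigl(1,M\lambda(S_2/\Xi)^{1/2}\bigr)\bigr].$$
As $S_2$ depends only on $\gamma_1,\dots,\gamma_{N/2}$, (21) bounds this by
$$\ll N^{-10}+\mathbb E\min\bigl(1,N^{0.005}M\lambda S_2^{1/2}\bigr)\ll N^{-10}+\mathbb E\min\bigl(1,N^{-0.445}w^*\bigr),$$
where $w^*=\max_{M\le n<N/2}w_n^{-1/2}$. Up to bounded factors, $w_n^{-1/2}$ is a nonnegative martingale of mean one. Doob's inequality gives $\Pr(w^*>t)\ll1/t$. The last expectation is therefore $O(N^{-0.445}\log N)$. ∎

## 7. Proof of Corollary 2

By Tate's theorem, an isogeny class of dimension $g$ over $\mathbb F_p$ is determined by its Frobenius polynomial $x^gf(x+p/x)$. Here $f$ is monic and integral of degree $g$, with all roots in $[-2\sqrt p,2\sqrt p]$.

Conversely, suppose such an $f$ is irreducible and $g\ge3$. Then $x^gf(x+p/x)$ is irreducible and has no real root. Over a prime field, Honda–Tate theory makes it the Frobenius polynomial of a simple abelian variety of dimension $g$ [W]. So Theorem 1(a) and (17), with $Y=\sqrt p$, give the stated formula with the positive constant $\Theta_g^+(2\sqrt p)$.

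It remains to identify this constant. We have $Q_P(\sqrt p\,z)=z^gf(1/z+pz)$. Its first $l$ coefficients are related to those of $f$ by an integral unipotent affine map; this holds for every $l$ as an identity of formal power series. Thus, in the coordinates $u_k$, the condition $\mathbf m\in\mathbb Z^l$ defines the same lattice as in the disc case with $X=\sqrt p$.

By §5, $\Theta_g^+(2\sqrt p)$ is the limit as $l\to\infty$ of the covolume of this lattice times the sum over it of the density of $(u_1^\infty,\dots,u_l^\infty)$. The dual lattice consists of the vectors $\xi_k=p^{k/2}c_k(\mathbf n)$. Poisson summation with $u_k^\infty=\sqrt{2/k}\,Z_k-1_{2\mid k}/k$ gives $\vartheta(p)$. ∎
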